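# Smooth Approximation of Incompressible Planar Deformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the planar Ball–Evans approximation problem under the incompressibility constraint. For $1\le p<\infty$, every area-preserving homeomorphism of class $W^{1,p}$ on a bounded Lipschitz domain is a strong $W^{1,p}$-limit of smooth area-preserving embeddings, and smooth clamped boundary values can be kept. For such boundary values and $p\ge2$, it follows that (i) smooth maps are dense among all $W^{1,p}$-maps with $\det Df=1$ and (ii) planar incompressible elasticity with $p$-growth has no Lavrentiev gap.

## 1 Introduction

Rubber is commonly modeled as an elastic material that may change its shape but not its volume. For a bounded Lipschitz domain $\Omega\subset\mathbb R^2$, the stored energy of a deformation $f\colon\Omega\to\mathbb R^2$ is
$$\mathcal E(f):=\int_\Omega W(Df)\,dx,$$
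and the standard example is the *neo-Hookean* density $W(F)=\operatorname{tr}(F^{\mathsf T}F)$. Let $f_0$ be a smooth embedding of a neighborhood of $\overline\Omega$ with $\det Df_0=1$. The clamped problem is to minimize $\mathcal E$ on the feasible set
$$\mathcal C^p:=\{f\in f_0+W^{1,p}_0(\Omega;\mathbb R^2)\mid \det Df=1\text{ a.e.}\}.$$
If the infimum over the smooth members of $\mathcal C^p$ is larger than the infimum over all of $\mathcal C^p$, one speaks of a *Lavrentiev gap*. Such gaps do occur in compressible planar elasticity with mixed boundary conditions [8].

This issue motivates the *Ball–Evans problem* [3]: is every Sobolev homeomorphism a strong limit of diffeomorphisms? In the plane, the answer is affirmative by the theorems of Iwaniec, Kovalev, and Onninen [14] and of Hencl and Pratelli [12]. Their approximations do not preserve the Jacobian, so they leave $\mathcal C^p$. The approximation theorems that do preserve it either give only uniform convergence or start from a $C^1$-diffeomorphism (see Table 1). To the best of our knowledge, the constrained problem has been open for every $p$.

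| | maps | convergence | also for inverses | $\det=1$ kept |
|---|---|---|---|---|
| [14], [12] | $W^{1,p}$-homeomorphisms | $W^{1,p}$ | – | – |
| [7] | bi-Lipschitz | $W^{1,p}$ | ✓ | – |
| [21] | $f,f^{-1}\in W^{1,1}$ | $W^{1,1}$ | ✓ | – |
| [20] | area-preserving homeomorphisms | uniform | ✓ | ✓ |
| [24], [2] | area-preserving $C^1$-diffeomorphisms | $C^1$ | ✓ | ✓ |
| here | area-preserving $W^{1,p}$-homeomorphisms | $W^{1,p}$ | ✓ | ✓ |

*Table 1: Approximation of planar homeomorphisms by diffeomorphisms, $1\le p<\infty$.*

Our strategy is taken from the work of Scholtes, Schumacher, and Wardetzky on inextensible elastic curves [22]. They pass between curves and polygons by *sampling* and *reconstruction* operators that may violate the constraints slightly. A *restoration* operator, built from a uniformly bounded right inverse of the linearized constraint, then removes the violation by a perturbation of comparable size. A priori bounds ensure that this perturbation costs little energy.

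The last point is the main obstacle here. To repair the Jacobian of a map $g$, one composes it with $\varphi^{-1}$, where $\det D\varphi=\det Dg$. This equation admits no Lipschitz estimate, even for data uniformly close to $1$ [5, 17]. Hence the correction is uncontrolled in $W^{1,p}$ if $Dg$ is only bounded in $L^p$.

We therefore have to manufacture the a priori bound. Our sampling operator changes $f$ on a set of area $o(\lambda^{-p})$ and returns a $C\lambda$-Lipschitz map, as does the Lipschitz truncation of Acerbi and Fusco [1]. The new feature is that the truncated map is *injective* and has Jacobian *uniformly close to one*. The linear dependence on $\lambda$ is exactly what restoration requires.

### 1.1 Main result

We call $f\in W^{1,p}(\Omega;\mathbb R^2)$ an *incompressible deformation* if it is continuous and injective, $\det Df=1$ a.e., and $|f(A)|=|A|$ for all Borel sets $A$. We write $\sigma_g:=\log\det Dg$ for the *logarithmic strain* of a map $g$.

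**Theorem 1.1 (Approximation Theorem).** *Let $\Omega\subset\mathbb R^2$ be a bounded Lipschitz domain, let $1\le p<\infty$, and let $f\in W^{1,p}(\Omega;\mathbb R^2)$ be an incompressible deformation.*

1. *Free boundary: There are $C^\infty$-embeddings $f_k$ of neighborhoods of $\overline\Omega$ with $\det Df_k=1$ such that $f_k\to f$ in $W^{1,p}(\Omega)$ and locally uniformly.*
2. *Clamped boundary: If $f$ extends continuously to $\overline\Omega$ with $f=f_0$ on $\partial\Omega$, then one can achieve in addition that $f_k=f_0$ near $\partial\Omega$, that $f_k\to f$ uniformly, and that $f_k^{-1}\to f^{-1}$ in $W^{1,p}(f_0(\Omega))$.*

For $p\ge2$, injectivity need not be assumed.

**Corollary 1.2 (No Lavrentiev Gap).** *Let $2\le p<\infty$. The smooth embeddings $f$ with $\det Df=1$ and $f=f_0$ near $\partial\Omega$ are strongly dense in $\mathcal C^p$. If $W$ is continuous on $SL(2)$ and $|W(F)|\le C(1+|F|^p)$, then the infimum of $\mathcal E$ over these embeddings equals $\inf_{\mathcal C^p}\mathcal E$.*

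We make no claim about three dimensions or about keeping nonsmooth boundary values. Both statements follow quickly from sampling (Theorem 4.2), approximate reconstruction (Proposition 5.1), and restoration (Proposition 5.2), so we prove them first. The remaining sections construct these three operators.

*Proof of Theorem 1.1.* We first make room at the boundary. Lemma B.1 provides a smooth flow $\kappa_s$ that, for small $s>0$, maps $\overline\Omega$ into $\Omega$ and has constant Jacobian $e^{cs}$ near $\overline\Omega$.

In Statement 1, the maps $e^{-cs/2}f\circ\kappa_s$ are incompressible deformations of neighborhoods of $\overline\Omega$. They converge to $f$ in $W^{1,p}(\Omega)$ and locally uniformly as $s\searrow0$.

In Statement 2, the mapping degree gives $f(\Omega)=f_0(\Omega)$. Extend $\psi:=f_0^{-1}\circ f$ by the identity. The maps $\kappa_s\circ\psi\circ\kappa_s^{-1}$ are incompressible and converge to $\psi$ uniformly and in $W^{1,p}(\Omega)$. So we may assume that $f_0=\mathrm{id}$ and that $f=\mathrm{id}$ outside a compact subset of $\Omega$.

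In both cases we may thus choose bounded open sets $\Omega\Subset V'\Subset V\Subset U$ such that $f$ is an incompressible deformation near $\overline U$. Fix a small $\eta>0$, to be specified below.

For large $\lambda$, Theorem 4.2 and Lemma 2.1 give a bi-Lipschitz map $g$ on $V$ with
$$|Dg|\le C_\eta\lambda,\qquad|\sigma_g|\le\eta,\qquad g=f\text{ outside }B_\lambda,\qquad\lambda^p|B_\lambda|\to0 .$$
Hence $Dg\to Df$ in $L^p(V)$ as $\lambda\to\infty$. Moreover,
$$\int_V|Dg|^{3p/2}\le(C_\eta\lambda)^{p/2}\int_V|Dg|^p,\qquad\int_V|\det Dg-1|^{3p}\le C|B_\lambda|.$$
For each $\lambda$ we apply Proposition 5.1 with sufficient accuracy. We obtain smooth embeddings $g_\lambda$ of $V'$ that converge to $f$ uniformly and in $W^{1,p}(V')$, and that satisfy
$$|\sigma_{g_\lambda}|\le4\eta,\qquad\|Dg_\lambda\|_{L^{3p/2}}=O(\lambda^{1/3}),\qquad\|\det Dg_\lambda-1\|_{L^{3p}}=o(\lambda^{-1/3}).\tag{1}$$

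Next we define a density $\rho_\lambda$ on a domain $O$.

- In the clamped case, $g_\lambda=\mathrm{id}$ outside a fixed compact subset of $\Omega$. Put $\rho_\lambda:=\det Dg_\lambda$ and $O:=\Omega$.
- In the free case, fix a cutoff function $\chi\in C_c^\infty(V')$ equal to $1$ near $\overline\Omega$, and a bump function $\theta_0$ of integral one supported outside $\overline{V'}$. Let $O$ be a large disc and put
$$\rho_\lambda:=1+\chi\,(\det Dg_\lambda-1)-\theta_0\int\chi\,(\det Dg_\lambda-1).$$

In either case, $\rho_\lambda-1$ has mean zero, is supported in a fixed compact subset of $O$, and is bounded by $C\eta$. We choose $\eta$ so small that Proposition 5.2 applies with $q=3p$. It yields diffeomorphisms $\varphi_\lambda$, compactly supported in $O$, with
$$\det D\varphi_\lambda=\rho_\lambda,\qquad\|\varphi_\lambda-\mathrm{id}\|_{W^{1,3p}}=o(\lambda^{-1/3}).$$
In particular, $\varphi_\lambda\to\mathrm{id}$ uniformly. So for large $\lambda$, the map $f_\lambda:=g_\lambda\circ\varphi_\lambda^{-1}$ is a smooth embedding with Jacobian one near $\overline\Omega$, and $f_\lambda\to f$ uniformly. In the clamped case it is the identity near $\partial\Omega$.

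In two dimensions, Cramer's rule gives $|(D\varphi_\lambda)^{-1}-I|\le C(|D\varphi_\lambda-I|+|\rho_\lambda-1|)$. Hölder's inequality and (1) now imply
$$\|Df_\lambda\circ\varphi_\lambda-Dg_\lambda\|_{L^p}\le\|Dg_\lambda\|_{L^{3p/2}}\,\|(D\varphi_\lambda)^{-1}-I\|_{L^{3p}}\longrightarrow0 .$$
Since $\rho_\lambda$ is bounded above and below, a change of variables gives $Df_\lambda-Df\circ\varphi_\lambda^{-1}\to0$ in $L^p(\Omega)$. Approximating $Df$ by continuous functions shows that $Df\circ\varphi_\lambda^{-1}\to Df$. Thus $f_\lambda\to f$ in $W^{1,p}(\Omega)$.

In the clamped case, the inverses converge uniformly, preserve area, and satisfy $Df_k^{-1}=(\operatorname{adj}Df_k)\circ f_k^{-1}$. The same formula holds for $f$ (see Section 2). So the preceding argument also gives their convergence in $W^{1,p}$. ∎

*Proof of Corollary 1.2.* Extend $f\in\mathcal C^p$ by $f_0$. A planar $W^{1,2}$-map with positive Jacobian is continuous and maps null sets to null sets [11]. If in addition $|Df|^2/\det Df$ is integrable, the map is a holomorphic function composed with an orientation-preserving homeomorphism [15].

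Hence $f$ is open, and a point outside $f_0(\partial\Omega)$ has as many preimages in $\Omega$, counted with positive multiplicities, as it has under $f_0$. By openness, $f(\Omega)$ misses $f_0(\partial\Omega)$. So $f$ is a homeomorphism onto $f_0(\Omega)$, and it preserves area by the area formula. Theorem 1.1 gives density, and $\mathcal E$ is strongly continuous on $\mathcal C^p$. ∎

## 2 Sobolev Setting

**Notation.** In Sections 2 and 4, $U$ is a bounded open set and $f$ is an incompressible deformation of class $W^{1,p}$ near $\overline U$. We write $\mathbb D(x,\varrho)$ for open discs and $|F|$ for the operator norm. Constants $c,C>0$ are independent of $f$ and $\lambda$. Thresholds for "large $\lambda$" may depend on all data.

Planar Sobolev homeomorphisms are differentiable almost everywhere [11]. If the Jacobian is positive almost everywhere, the inverse lies in $W^{1,1}_{\mathrm{loc}}$ [10]. Hence $f$ preserves orientation, $Df^{-1}\circ f=\operatorname{adj}Df$, and $|Df^{-1}|\circ f=|Df|$. So $f^{-1}$ is also an incompressible deformation, and the setting is symmetric in source and target.

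### 2.1 A Priori Estimates

Let $M$ be the Hardy–Littlewood maximal operator. For $\lambda\ge1$, define the open *bad set* and the *good set*
$$B=B_\lambda:=\{x\in U\mid M(1_U|Df|)(x)>\lambda\ \text{ or }\ M(1_{f(U)}|Df^{-1}|)(f(x))>\lambda\},\qquad G:=U\setminus B .$$
Each $x\in B$ carries two length scales,
$$r(x):=\operatorname{dist}(x,\mathbb R^2\setminus B),\qquad r'(x):=\operatorname{dist}(f(x),\mathbb R^2\setminus f(B)).$$

**Lemma 2.1 (A Priori Estimates).** *As $\lambda\to\infty$, one has $\lambda^p|B_\lambda|\to0$ and $\sup(r+r')\to0$. If $f=\mathrm{id}$ outside a compact subset of $U$, then $B_\lambda$ eventually lies in any given neighborhood of that set. For compact $K\subset U$ and large $\lambda$, the following hold.*

1. *If $z\in G\cap K$ and $|x-z|$ is below a threshold independent of $\lambda$, then*
$$(C\lambda)^{-1}|x-z|\le|f(x)-f(z)|\le C\lambda|x-z|.$$
2. *At each $x\in B\cap K$, one has $(C\lambda)^{-1}r\le r'\le C\lambda r$ and*
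$$\int_{\mathbb D(x,r)}|Df|\le C\lambda r^2,\qquad\int_{f^{-1}(\mathbb D(f(x),r'))}|Df|\le C\lambda r'^2 .$$

*Proof.* The weak type estimate for $M$ and the preservation of area give
$$\lambda^p|B|\le C\int_{U\cap\{|Df|>\lambda/2\}}|Df|^p\longrightarrow0 .$$
Also $\pi r^2\le|B|$ and $\pi r'^2\le|B|$. At distance $d$ from the set $\{f\neq\mathrm{id}\}$, both maximal functions are at most $1+d^{-2}\|Df\|_{L^1(U)}$. This proves the first assertions.

As $f$ is a homeomorphism, the diameter of $f(\mathbb D(z,\varrho))$ is at most the length of $f(\partial\mathbb D(z,s))$ for every $s\in(\varrho,2\varrho)$. Averaging over $s$ bounds it by $\varrho^{-1}\int_{\mathbb D(z,2\varrho)}|Df|\le4\pi\lambda\varrho$. The same holds for $f^{-1}$, which proves Statement 1.

For Statement 2, let $z$ be a point outside $B$ nearest to $x$. For large $\lambda$ it lies in $G$ and in a fixed compact neighborhood of $K$. Statement 1 gives $r'\le C\lambda r$, and the inclusion $\mathbb D(x,r)\subset\mathbb D(z,2r)$ gives the first integral bound. The other two bounds follow by symmetry. ∎

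### 2.2 Covering by Small Sets

Call a set $X\subset B$ *$t$-small* if $\operatorname{diam}X\le t\inf_Xr$ and $\operatorname{diam}f(X)\le t\inf_Xr'$. Throughout, $t>0$ is below a sufficiently small absolute constant. Since $r$ and $r'$ are $1$-Lipschitz functions of $x$ and $f(x)$, respectively, a chain of boundedly many overlapping $t$-small sets is $Ct$-small.

**Lemma 2.2 (Covering).** *There is a locally finite cover of $B$ by connected open $Ct$-small sets $W_i$, with points $x_i\in W_i$, such that for compact $K\subset U$, large $\lambda$, and $x\in B\cap K$,*
$$\sum_{|x_i-x|\le r(x)/2}r(x_i)\,r'(x_i)\le\frac{C\lambda}{t^2}\,r(x)^2,\qquad\sum_{|f(x_i)-f(x)|\le r'(x)/2}r(x_i)\,r'(x_i)\le\frac{C\lambda}{t^2}\,r'(x)^2 .\tag{2}$$

*Proof.* For $x\in B$, put $a(z):=|z-x|/r(x)$ and $b(z):=|f(z)-f(x)|/r'(x)$. Let $X_t(x)$ be the component of $\{a<t,\ b<t\}$ that contains $x$. Wherever Lemma 2.1 applies, we claim that
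$$\int_{X_t(x)}(|Df|+\lambda)\ge c\,t^2\,r(x)\,r'(x).\tag{3}$$

One of the functions $a,b$ takes all values in $(0,t/4)$ on $X_{t/4}(x)$. By symmetry, assume that $a$ does. For $s\in(t/8,t/4)$, the circle $\{a=s\}$ then meets $X_{t/4}(x)$, and there are two cases.

- The circle lies in $X_t(x)$. Its length times $\lambda$ is at least $ct\lambda r\ge c'tr'$.
- The circle leaves $X_t(x)$. Then it contains an arc in $X_t(x)$ whose image has length at least $tr'/2$.

The map $f$ is absolutely continuous on almost every such circle. Integrating over the radii proves (3).

Choose a maximal family of pairwise disjoint sets $X_t(x_i)$. It is locally finite, since (3) holds on every compact subset of $B$ if $\lambda$ is replaced by a local bound for $r/r'+r'/r$. Let $W_i$ be the union of all sets $X_t(x)$ that meet $X_t(x_i)$. These sets are connected and $Ct$-small, and they cover $B$ by maximality.

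The sets $X_t(x_i)$ belonging to the first sum in (2) are disjoint and lie in $\mathbb D(x,r(x))$. So (3) and Lemma 2.1 bound that sum. The second sum is symmetric. ∎

## 3 Discrete Setting

**Notation.** We abbreviate "piecewise linear" by PL and write $J_u:=|\det Du|$. A *mesh* is a locally finite edge-to-edge tiling of an open set by convex polygons, taken from a fixed finite list of shapes up to similarity. A *$t$-perturbation* of a mesh is an embedding of its edge graph that maps each edge $e$ into its $t|e|$-neighborhood and moves the ends of $e$ by at most $t|e|$.

### 3.1 Meshes and Extensions

**Lemma 3.1 (Perturbed Meshes).** *For small $t$, the perturbed boundary of each cell $Q$ bounds a closed disc $\tilde Q$, with the same orientation. The sets $Q$ and $\tilde Q$ differ only within distance $Ct\operatorname{diam}Q$ of $\partial Q$. The discs $\tilde Q$ tile the same open set as the mesh.*

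*Proof.* The perturbed boundary is a Jordan curve, and it is homotopic to $\partial Q$ within the stated neighborhood. So their winding numbers agree outside that neighborhood, which proves the first two claims.

Let $y$ be a point of the open set that is not on the perturbed graph. Consider all cells that touch a cell containing $y$. In the sum of their perturbed boundaries, the inner edges cancel and the outer edges stay away from $y$. So their winding numbers about $y$ add up to one. No other $\tilde Q$ reaches $y$. ∎

This proof is local, so it also applies to a portion of a mesh, away from its rim.

The next lemma prescribes Jacobians on discs of bounded complexity. Its proof is deferred to Appendix A.

**Lemma 3.2 (Extension).** *Let $D$ be a triangulated polygon, let $\Gamma\ge1$, and let $\mathcal F$ be a compact set of embeddings $\partial D\to\mathbb R^2$ that are affine on each edge. There is a constant $C(D,\mathcal F,\Gamma)$ with the following property. Suppose that $b\in\mathcal F$, that $\rho\colon D\to[\Gamma^{-1},\Gamma]$ is constant on each triangle, and that $\int_D\rho$ is the area enclosed by $b$. Then $b$ extends to a PL embedding $u$ with $J_u=\rho$ and $|Du|\le C(D,\mathcal F,\Gamma)$.*

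### 3.2 Drawing with Prescribed Areas

We also need a statement whose constant is independent of the number of triangles and of the prescribed areas.

A *weighted disc* is a disc $D$ glued along edges from finitely many copies of the equilateral triangle of area one, together with weights $w(T)>0$ of sum one. Each triangle is embedded in $D$, but two triangles may share several edges. Derivatives of maps on $D$ are computed in these triangles.

Four boundary vertices are marked, in cyclic order, as *west*, *north*, *east*, and *south*. We assume that no two of them are adjacent on $\partial D$, and that west and east each belong to only one triangle. The four boundary edges at west and east are called *long*, and the other boundary edges are called *short*. We write $T_e$ for the triangle containing a boundary edge $e$, and we put $R:=[0,1]\times[-1,1]$.

**Proposition 3.3 (Drawing).** *There is an absolute constant $c_0>0$ with the following property. Let $D$ be a weighted disc, $\theta\in(0,1]$, and $\Gamma\ge1$. Suppose that each short edge is given a length $\ell(e)$ with $w(T_e)/\Gamma\le\ell(e)\le c_0\,w(T_e)$. Then there is a PL homeomorphism $u\colon D\to R$ with these properties:*

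1. *Lipschitz bound: $|Du|\le C(\theta,\Gamma)$.*
2. *Area consistency: $e^{-\theta}\le J_u/(2w(T))\le e^{\theta}$ on each triangle $T$.*
3. *Boundary values: West, north, east, and south go to the midpoints of the left, top, right, and bottom sides. Each short edge $e$ is mapped affinely onto a horizontal segment of length $\ell(e)$. Each long edge is mapped affinely on each of its halves, and its midpoint goes to a corner of $R$.*

We cut $D$ open along two trees to obtain a rectangle. We then close the cuts by a one-dimensional rearrangement in the manner of Knothe [16], using the classical coding of a plane tree by its contour.

*Proof.* **Step 1: Cutting into columns.** Choose a spanning tree of the dual graph of $D$. Follow its path from west to east, and make a detour around each side branch. This gives a simple arc $\beta$ from west to east that otherwise avoids $\partial D$ and all vertices. It visits every triangle and crosses each edge at most twice. We place the crossings at the midpoints or at the trisection points of the edges.

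At each crossing, mark a segment of the edge on either side, of one tenth of its length, and call it a *rung*. At west and east, the long edges serve as rungs.

The arc $\beta$ cuts each triangle into pieces, bounded alternately by subarcs of $\beta$ and by paths in the boundary of the triangle. If a piece has $k\ge2$ such paths, join an interior point of the piece to the far end of one rung on each path. This splits the piece into $k$ parts. Now every part is bounded by one subarc of $\beta$, two rungs, and one further path, which we call its *roof*.

The two parts along a subarc of $\beta$ form a *column* $S$, which is a disc inside a single triangle. Only finitely many combinatorial patterns can occur in a triangle, and we fix a polygonal realization of each. Let $c_0$ be the minimum of $1/12$ and of all the numbers $|S|/4$.

Give a column $S\subset T$ the width $w(T)|S|$. In the order given by $\beta$, these widths partition $[0,1]$ into intervals $I_S$. We map $S$ onto $I_S\times[-1,1]$ with the following boundary values.

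- The rungs go affinely to the halves of the vertical sides. The exceptions are the long edges: they are mapped affinely on each half, with their midpoints going to height $\pm1/(1+\theta)$.
- The northern roof goes to the top and the southern roof to the bottom, affinely on each roof edge. A short edge $e$ receives an interval of length $\ell(e)$. The other edges of that roof share the remaining length equally.

Every roof has an edge that is not in $\partial D$, and the short edges use at most $3/4$ of $I_S$. So each roof interval has length at least $w(T)/C(\Gamma)$. After rescaling $I_S$ to unit length, Lemma 3.2 applies. It gives PL coordinates $(s,\tau)$ on $S$ with
$$|Ds|\le C(\theta,\Gamma)\,w(T),\qquad|D\tau|\le C(\theta,\Gamma),\qquad J_{(s,\tau)}=2w(T).\tag{4}$$
Their inverses fit together to a continuous surjection $\pi\colon R\to D$. It identifies points only within the top side and within the bottom side.

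**Step 2: A height function.** We treat the northern half; the southern half is handled in the same way. The part of $D$ north of $\beta$ is a disc that deformation retracts onto the union $\mathcal T$ of the northern roofs. So $\mathcal T$ is a tree. The northern short edges form a path $P\subset\mathcal T$. The walk $\gamma(s):=\pi(s,1)$ goes from one end of $P$ to the other. It traverses each edge of $P$ once and every other edge of $\mathcal T$ twice.

Direct the edges outside $P$ away from $P$. For such an edge $e$, let $a(e)$ be the total length of its two parameter intervals. Let $A(e)$ be the sum of $a$ over $e$ and all edges beyond $e$. Define $z\colon\mathcal T\to[0,\theta]$, affine on each edge, by
$$z=\theta\text{ on }P,\qquad z(\operatorname{head}e)=z(\operatorname{tail}e)\,\bigl(1-a(e)/A(e)\bigr).$$
Then $z$ decreases strictly away from $P$, and it vanishes exactly at the leaves outside $P$. We write $z(s)$ for $z(\gamma(s))$.

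Consider Lebesgue measure on the parameter intervals of $e$ and of all edges beyond $e$. Its image under $z$ has constant density $A(e)/z(\operatorname{tail}e)$ on $[0,z(\operatorname{tail}e)]$. Indeed, $e$ itself contributes this density on $[z(\operatorname{head}e),z(\operatorname{tail}e)]$. If there are edges beyond $e$, then by induction they contribute $(A(e)-a(e))/z(\operatorname{head}e)$ on the remaining interval, which is the same number.

Let $\mu=\mu_1+\mu_2\le1/4$ be the parameter length of $P$, where $\mu_1$ belongs to the part before north. Summing over all branches gives
$$|\{s\mid z(s)\ge\zeta\}|=1-(1-\mu)\,\zeta/\theta\qquad\text{for }0\le\zeta\le\theta.\tag{5}$$

**Step 3: Closing the cuts.** First stretch $[0,1]\times[0,1]$ onto the region $\{0\le y\le1+z(s)\}$. To do so, split the rectangle under each roof interval by a diagonal, move its upper corners vertically to the graph of $1+z$, and interpolate affinely. The Jacobian lies in $[1,1+\theta]$. Moreover, $|\partial_sy|$ is at most $\theta$ divided by the length of the interval. By (4), the new coordinate satisfies $|Dy|\le C(\theta,\Gamma)$ on $D$.

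Now define $\Phi(s,y):=(s,y)$ for $y\le1$, and
$$\Phi(s,1+\zeta):=\Bigl(\bigl(\tfrac12-\mu_1\bigr)\tfrac{\zeta}{\theta}+\bigl|\{s'\le s\mid z(s')\ge\zeta\}\bigr|,\ 1+\zeta\Bigr)\qquad\text{for }0\le\zeta\le z(s).$$
This map is PL and has Jacobian one. By (5), it is $C/\theta$-Lipschitz. Its image is the unit square with a trapezoid of height $\theta$ on top. The upper side of the trapezoid lies over $[\frac12-\mu_1,\frac12+\mu_2]$.

We claim that $\Phi$ makes exactly the identifications that $\pi$ makes. Two points $(s,1+\zeta)$ and $(s',1+\zeta)$ with $s<s'$ have the same image if and only if $\{z\ge\zeta\}\cap[s,s']$ is a null set. This means that $z(s)=z(s')=\zeta$, and that $z<\zeta$ in between except at finitely many parameters. In that case the walk traverses no edge of $P$ between $s$ and $s'$ and stays in the part of $\mathcal T$ hanging from $\gamma(s)$. The only point of height $\zeta$ in that part is $\gamma(s)$, so $\gamma(s')=\gamma(s)$.

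Conversely, suppose that $\gamma(s)=\gamma(s')$. The traversal counts in Step 2 force the walk to stay in the part hanging from that point between $s$ and $s'$. So the set above is null, which proves the claim.

Finally, flatten the trapezoid by the inverse of a stretching map as above. The slopes of its sides are at most $4\theta$, so this map is $C$-Lipschitz, and its Jacobian lies in $[(1+\theta)^{-1},1]$.

Together with the southern half, we obtain a PL surjection $R\to R$ with the same fibers as $\pi$. It descends to a PL homeomorphism $u\colon D\to R$, and Statements 1 and 2 follow from the bounds above. The short edges are laid consecutively with lengths $\ell(e)$, and north goes to $(\frac12,1)$. The points $(0,1/(1+\theta))$ and $(1,1/(1+\theta))$ go to the upper corners, and the composite map is affine on the vertical segments above and below them. This gives Statement 3. ∎

## 4 Sampling

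We place one mesh on $B$ and another on $f(B)$. Of the map $f$ we retain only the way in which the two meshes overlap and the areas of the overlaps. We then draw this weighted complex twice, once in each mesh.

**Notation.** Take a dyadic Whitney decomposition of $B$ and subdivide it uniformly. Triangulate each square by joining its center to all corners of squares on its boundary. Split each triangle into three quadrilaterals, using its barycenter and its edge midpoints. This gives a mesh $\mathcal Q$ with $c\,r\le\operatorname{diam}Q\le r/10$ on each cell $Q$.

Call the edge midpoints *odd* vertices and the other vertices *even*. The two kinds alternate around each cell. Let $\mathcal Q'$ be the analogous mesh of $f(B)$. Its cells have diameters comparable to $r'$.

### 4.1 Overlay of the Meshes

The edges of $\mathcal Q$ and of $f^{-1}(\mathcal Q')$ may cross far too often. We reroute both so that only boundedly many crossings remain for each set $W_i$ of Lemma 2.2.

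**Proposition 4.1 (Overlay).** *There are locally finite polygonal graphs $\mathcal G,\mathcal G'\subset B$ with the following properties:*

1. *Proximity: $\mathcal G$ is a $Ct$-perturbation of $\mathcal Q$, and $f(\mathcal G')$ is a $Ct$-perturbation of $\mathcal Q'$.*
2. *General position: The two graphs meet only in transversal crossings, away from the perturbed mesh vertices.*
3. *Node count: Call these crossings and vertices nodes. Each node can be assigned to an index $i$ such that it lies in a $Ct$-small set together with $x_i$, and each index receives at most $C$ nodes.*

*Proof.* **Step 1: A forest of small trees.** Choose compact connected sets $K_i\subset W_i$ that still cover $B$. Choose a locally finite triangulation of $B$ so fine that every triangle meeting $K_i$ lies in $W_i$. The edges of these triangles form a connected graph $H_i$. The graphs $H_i$ cover the edge graph $H$ of the triangulation.

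Call two indices $i,j$ *related* if $\{x_i,x_j\}$ is $t$-small. Choose a maximal set of pairwise unrelated representatives, and assign every index to a related representative. This divides the indices into groups. The union of the $W_i$ in a group is $Ct$-small.

Each such union meets at most $n_0$ others, for an absolute constant $n_0$. Indeed, rescale source and target by the local values of $1/(tr)$ and $1/(tr')$. The points $(x_i,f(x_i))$ of the representatives in question are then $c$-separated in a ball of radius $C$ in $\mathbb R^4$. So we can color the groups with $n_0+1$ colors in such a way that unions of equal color are disjoint.

Go through the indices color by color and grow a rooted forest in $H$. If $H_i$ contains no vertex of the current forest, add one of its vertices as a new root. Then attach all remaining vertices of $H_i$ by edges of $H_i$.

Along the path from any vertex to its root, the colors do not increase, and consecutive edges of equal color belong to the same group. So the path is covered by a chain of at most $n_0+1$ unions. Thus we obtain a spanning forest of $Ct$-small trees, and each index creates at most one tree.

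Thicken the trees to disjoint $Ct$-small polygonal discs. Thicken the edges of $H$ between different trees to disjoint thin bands joining these discs.

**Step 2: Routing.** We describe the construction for $\mathcal Q$. For $\mathcal Q'$ it is the same, applied to the preimages of the edges and with distances measured in the target.

For each mesh vertex, choose a disc that contains a vertex of a fine triangle containing it. Follow each mesh edge, from one end to the other, by a finite walk through nearby discs and bands. Erase the loops of this walk. The resulting simple path stays within $Ctr$ of the edge and progresses along it monotonically, up to errors $Ctr$.

The angles of the mesh are bounded below. Hence two paths can share a disc only if their edges have a common end, and then only within initial portions that stay within $Ctr$ of that end.

At each mesh vertex, treat the incident paths in turn. Find the last disc that the current path shares with the preceding ones, and replace its initial portion by their route to that disc. Afterwards the paths at this vertex form a plane tree. The modifications at different mesh vertices do not interfere.

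In a thickened plane tree, the routes from the root to the leaves can be drawn side by side, so that they meet only at the root. Doing so gives a $Ct$-perturbation of the mesh. It meets each disc in boundedly many disjoint arcs, or in a star with boundedly many legs.

**Step 3: Crossings.** Let the two perturbed meshes run in different halves of each band. Identify each disc, by a PL homeomorphism, with a convex polygon that has the ends of all its arcs among its corners. Replace the arcs and legs by straight segments, with the centers of the stars in general position. All nodes now lie in the discs, and each disc contains at most $C$ of them. Assign them to the index that created the disc. ∎

### 4.2 Sampling Operator

**Theorem 4.2 (Sampling Operator).** *For every $\eta\in(0,1]$ there is a constant $C_\eta$, depending only on $\eta$, with the following property. For open $V\Subset U$ and large $\lambda$, there is a homeomorphism $g=\mathcal S_\lambda(f)\colon U\to f(U)$ such that:*

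1. *Proximity: $g=f$ outside $B_\lambda$, and $\mathcal S_\lambda(f)\to f$ uniformly as $\lambda\to\infty$.*
2. *A priori bound: $g$ is bi-Lipschitz on $V$, and $|Dg|\le C_\eta\lambda$ a.e. on $V$.*
3. *Approximate feasibility: $|\sigma_g|\le\eta$ a.e. on $V$.*

*Proof.* We fix a small $t$, depending only on $\eta$. The construction is carried out on all of $B$. The estimates are asserted on a fixed compact neighborhood of $\overline V$ in $U$, for large $\lambda$.

**Step 1: The weighted complex.** By Proposition 4.1 and Lemma 3.1, the graphs $\mathcal G$ and $\mathcal G'$ give two tilings of $B$ by polygonal discs $\tilde Q$ and $\tilde Q'$. Here $f(\tilde Q')$ is the perturbed cell of $Q'\in\mathcal Q'$. Since $f$ preserves area,
$$|\tilde Q|=(1+O(t))\,|Q|,\qquad|\tilde Q'|=(1+O(t))\,|Q'|.$$

Call the components of the sets $\tilde Q\cap\tilde Q'$ *faces*. By general position, a face $F$ is a compact planar surface. It contains the interior of each of its Jordan curves, so it is a closed disc. Its boundary contains $k\ge2$ nodes, which divide it into $k$ arcs.

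Put a new vertex on each of these arcs and one in the interior of $F$. Divide $F$ into $2k$ topological triangles, two for each node $n$ of $F$:

- the *corner triangle*, spanned by $n$ and the two new vertices next to it on $\partial F$;
- the *inner triangle*, spanned by the same two new vertices and the interior vertex.

We identify $B$ with the abstract surface obtained by gluing equilateral triangles of area one in this pattern. We give the two triangles the weights
$$w_n\quad\text{and}\quad w_n+\frac{|F|}{k},\qquad\text{respectively, where}\qquad w_n:=\frac{t^3\,r(n)\,r'(n)}{\lambda}.$$

Let $m(Q)$ and $m(Q')$ be the total weights in $\tilde Q$ and $\tilde Q'$. Each node belongs to boundedly many faces. By the node count and (2), the terms $w_n$ contribute at most $Ct|Q|$ and $Ct|Q'|$, respectively. Hence
$$m(Q)=(1+O(t))\,|Q|,\qquad m(Q')=(1+O(t))\,|Q'|.\tag{6}$$

**Step 2: Two drawings.** With the weights divided by $m(Q)$, the set $\tilde Q$ is a weighted disc. Its odd vertices serve as west and east, and its even vertices as north and south.

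A short edge $e$ separates two discs $\tilde Q_1$ and $\tilde Q_2$. On both sides it belongs to a corner triangle at the same node $n$. Put
$$\ell(e):=\frac{c_0\,w_n}{\max\{m(Q_1),m(Q_2)\}}.$$
Then Proposition 3.3 applies with $\theta=t$. Wherever (6) holds, $\Gamma$ is an absolute constant.

We follow the resulting drawing by a PL homeomorphism $R\to Q$ with constant Jacobian and Lipschitz constant $C\operatorname{diam}Q$. By Lemma 3.2, we may require that it maps the side midpoints of $R$ to the corresponding vertices of $Q$, maps the corners of $R$ to the side midpoints of $Q$, and is affine on the boundary in between.

The boundary values on a mesh edge now depend only on the lengths $\ell(e)$ along that edge. So the drawings of adjacent cells agree, and they form an orientation-preserving homeomorphism $u\colon B\to B$ with $u(\tilde Q)=Q$.

In the same way, and with the *same weights*, we obtain an orientation-preserving homeomorphism $v\colon B\to f(B)$ with $v(\tilde Q')=Q'$. On an abstract triangle $T$ at the node $n$, Proposition 3.3 and (6) give
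$$|Du|\le C_t\,r(n),\qquad|Dv|\le C_t\,r'(n),\qquad J_u=(1+O(t))\,w(T),\qquad J_v=(1+O(t))\,w(T).$$

Define $g:=v\circ u^{-1}$ on $B$ and $g:=f$ on $G$. On $B$, this map is locally PL and $|\sigma_g|\le Ct\le\eta$. A $2\times2$ matrix satisfies $|F^{-1}|=|F|/|\det F|$, and $w(T)\ge w_n$. Therefore
$$|Dg|\le\frac{|Dv|\,|Du|}{J_u}\le C_t\,\frac{r(n)\,r'(n)}{w_n}\le C_\eta\lambda .$$

**Step 3: Gluing to the good set.** The map $g\colon U\to f(U)$ is bijective. For $x\in B$ and $y:=u^{-1}(x)$, the construction gives
$$|x-y|\le r(x)/2,\qquad|g(x)-f(y)|\le r'(y).$$
These inequalities show that $g$ is continuous at the points of $G$, so it is a homeomorphism. As $\sup(r+r')\to0$, they also prove Statement 1.

Let $z\in G$ be close to $x$. Then $r(y)\le|y-z|\le2|x-z|$, and Lemma 2.1 yields
$$|g(x)-g(z)|\le r'(y)+|f(y)-f(z)|\le C\lambda\,|x-z|.$$
The same bound holds for $x\in G$. A short segment either lies in $B$ or contains a point of $G$, so $g$ is locally $C_\eta\lambda$-Lipschitz near $\overline V$. By symmetry, the same holds for $g^{-1}$ near $g(\overline V)$. This proves Statement 2. Finally, $Dg=Df$ a.e. on $G\cap V$, which completes the proof of Statement 3. ∎

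## 5 Reconstruction

We now return from bi-Lipschitz maps to smooth ones. We first smooth the map while keeping its strain small, and we then remove the strain.

### 5.1 Approximate Reconstruction Operator

**Proposition 5.1 (Approximate Reconstruction Operator).** *Let $g\colon V\to\mathbb R^2$ be bi-Lipschitz with $\det Dg>0$ and $|\sigma_g|\le\eta$ a.e., where $0<\eta\le1$. For open $V'\Subset V$ there are smooth embeddings $g_k\colon V'\to\mathbb R^2$ with the following properties:*

1. *Proximity: $g_k\to g$ uniformly and in $W^{1,s}(V')$ for every $s<\infty$.*
2. *Strain consistency: $|\sigma_{g_k}|\le4\eta$.*
3. *Locality: If $g=\mathrm{id}$ outside a compact set, then eventually $g_k=\mathrm{id}$ outside any given neighborhood of that set.*

Without Statement 2, results of this type are due to Daneri and Pratelli [7] and Mora-Corral and Pratelli [18]. The use of radial segments in Step 1 comes from [7].

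*Proof.* **Step 1: PL approximation.** Let $L$ be the bi-Lipschitz constant of $g$, and let $\delta>0$ be small in terms of $L$ and $\eta$. Cover a compact neighborhood of $\overline{V'}$ by an equilateral triangular grid of side $h$. Rescale source and target by $1/h$.

Let $\gamma\colon[0,1]\to\mathbb R^2$ be the restriction of $g$ to an edge. Choose a *middle arc* $\gamma([t_0,t_1])$ that joins the circles of radius $\delta$ about $\gamma(0)$ and $\gamma(1)$ and avoids the two open discs. Both $t_0$ and $1-t_1$ lie in $[\delta/L,L\delta]$. So the middle arcs of different edges are at least $\delta/(2L^2)$ apart.

Call a simple polygonal path from $\gamma(0)$ to $\gamma(1)$ *admissible* if

- its first and last segments are longer than $\delta$,
- it meets each of the two closed discs in just one radius, and
- outside the open discs, it stays at distance less than $\delta/(4L^2)$ from the middle arc.

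Admissible paths exist: push the middle arc slightly off the discs and choose a simple polygonal path close to it. Admissible paths of different edges meet only at common ends. If $\gamma$ is within a sufficiently small distance $\delta'$ of its affine interpolant, then that interpolant is admissible, and we always choose it.

Up to translation, the possible triples $(\gamma,t_0,t_1)$ form a compact set. An admissible path remains admissible for nearby triples if we move its end points along. So we can cover this set by finitely many compact sets, with a continuous choice of admissible paths on each. The resulting maps on the boundaries of the grid triangles belong, up to translation, to finitely many compact families of embeddings. These families do not depend on $h$.

The preimages of the chosen paths under $g$ form a $C(L)\delta$-perturbation of the grid. By Lemma 3.1, the polygons bounded by the paths do not overlap, and the polygon belonging to a triangle $T$ has area $(1+O_L(\delta))\,|g(T)|$.

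Use Lemma 3.2 to map $T$ onto this polygon with constant Jacobian. If all three paths are affine interpolants, use the affine map. After scaling back, we obtain PL embeddings $g^h$ near $\overline{V'}$ with $|\sigma_{g^h}|\le2\eta$ and $|Dg^h|\le C(L,\eta)$. They converge to $g$ uniformly.

If $g$ is differentiable at $x$, then for small $h$ the map $g^h$ is the affine interpolant of $g$ on each triangle containing $x$. So $Dg^h\to Dg$ almost everywhere along any sequence $h\to0$, and hence in every $L^s$ with $s<\infty$.

**Step 2: Smoothing.** We may now assume that $g$ is PL with $|\sigma_g|\le2\eta$. Let $\omega$ be a radial mollifier supported in the unit disc.

Near an open edge, $g$ has the form $Ax+a\,(\nu\cdot x)_+$, up to translations. Its mollification is $Ax+a\,\psi(\nu\cdot x)$ with $0\le\psi'\le1$. The determinant is affine along rank-one lines, so the bound on the strain persists. This model is also injective: after applying $A^{-1}$, its $\nu$-component is a strictly increasing function of $\nu\cdot x$.

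Near a vertex, $g$ agrees up to translations with a positively homogeneous bi-Lipschitz homeomorphism $H$ of the plane. If $H$ is linear, mollification does not change it. Otherwise, notice that $H*\omega-H$ is bounded, so $H*\omega$ can identify only points at bounded distance. Far from the origin, such points lie in a common edge model. Hence $H*\omega$ is a proper embedding outside a large disc.

By the smooth Schoenflies theorem, $H*\omega$ agrees outside a larger disc with a diffeomorphism $\hat H$ of the plane. Choose a smooth density $j$ with $|\log j|\le4\eta$ such that $j-\det D\hat H$ has compact support and integral zero. This is possible because a fixed mass defect can be spread over an arbitrarily large disc.

By Moser's theorem [19], two positive smooth densities on the plane whose difference has compact support and integral zero are related by a compactly supported diffeomorphism. So there is a diffeomorphism $\tilde H$ with Jacobian $j$ that equals $H*\omega$ outside a compact set.

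Define $g_\varepsilon$ as the mollification of $g$ at scale $\varepsilon$, replaced near each such vertex by $\varepsilon\tilde H(\cdot/\varepsilon)$. Then $|\sigma_{g_\varepsilon}|\le4\eta$ and $|g_\varepsilon-g|=O(\varepsilon)$. The gradients are bounded uniformly in $\varepsilon$, and $g_\varepsilon=g$ outside a set of area $O(\varepsilon)$.

Two points with the same image under $g_\varepsilon$ are $O(\varepsilon)$ apart. For small $\varepsilon$ they lie in a common injective model, so they coincide. This proves Statements 1 and 2. Neither step changes the map at a fixed distance from the set $\{g\neq\mathrm{id}\}$, which gives Statement 3. ∎

### 5.2 Restoration Operator

The linearization of the constraint at the identity is the divergence. In place of the Newton–Kantorovich iteration of [22], we use a right inverse in continuous time. The construction combines Moser's flow [19] with Yudovich's treatment of log-Lipschitz velocities [23]. For the passage from exponential integrability of the velocity gradient to Sobolev bounds on the flow, compare [6].

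**Proposition 5.2 (Restoration Operator).** *Let $O\subset\mathbb R^2$ be a bounded domain, let $K\subset O$ be compact, and let $2<q<\infty$. There are $\eta_0>0$ and $C$, depending only on these data, with the following property. For each smooth $\rho$ with*
$$\rho=1\text{ outside }K,\qquad\int(\rho-1)=0,\qquad|\rho-1|\le\eta_0,$$
*there is a smooth diffeomorphism $\varphi$, compactly supported in $O$, such that:*

1. *Feasibility: $\det D\varphi=\rho$.*
2. *Proximity: $\|\varphi-\mathrm{id}\|_{W^{1,q}}\le C\,\|\rho-1\|_{L^q}$.*

*Proof.* **Step 1: A right inverse.** Fix a compact neighborhood $K'$ of $K$ and a smooth domain $O'$ with $K'\subset O'\Subset O$. Fix $\chi,\vartheta\in C_c^\infty(O')$ with $\chi=1$ near $K'$ and $\int\vartheta=1$. Let $N$ be the fundamental solution of the Laplacian.

Let $\mathcal B_0$ be Bogovskiĭ's operator on $O'$ [9, Section III.3]. It is a linear right inverse of the divergence on functions of mean zero. It preserves $C^\infty_c(O')$ and is bounded from $W_0^{k,2}$ to $W_0^{k+1,2}$ for every $k$. For bounded $\xi$ supported in $K'$, put
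$$\mathcal B\xi:=\chi\,\nabla(N*\xi)-\mathcal B_0\Bigl(\nabla\chi\cdot\nabla(N*\xi)+\vartheta\int\xi\Bigr).$$
The argument of $\mathcal B_0$ has mean zero, and each of its $C^k$-norms is bounded by a multiple of $\|\xi\|_{L^1}$. We have
$$\operatorname{div}\mathcal B\xi=\xi-\vartheta\int\xi .$$
The classical estimates for the Newtonian potential carry over to $\mathcal B$:

- $\mathcal B\xi$ is bounded and log-Lipschitz, with constants $C\|\xi\|_{L^\infty}$.
- $\mathcal B$ is bounded from $C^{k,\alpha}$ to $C^{k+1,\alpha}$ for $0<\alpha<1$.
- The Calderón–Zygmund inequality holds in the form
$$\|D\mathcal B\xi\|_{L^s}\le C\,s\,\|\xi\|_{L^s}\qquad\text{for all }2\le s<\infty.\tag{7}$$

**Step 2: The flow.** Let $\eta_0\le1/2$. For $\tau\in[0,1]$, put
$$\rho_\tau:=1+\tau(\rho-1),\qquad a_\tau:=\partial_\tau\log\rho_\tau=(\rho-1)/\rho_\tau .$$
Consider the closed convex set of continuous functions $\xi$ on $[0,1]\times\mathbb R^2$ that vanish outside $[0,1]\times K'$ and satisfy $|\xi|\le2\eta_0$.

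For such $\xi$, the log-Lipschitz field $v_\tau:=\mathcal B\xi_\tau$ has a unique flow $\varphi_\tau$. The flow and its inverse are Hölder continuous in $(\tau,x)$, uniformly in $\xi$, and they depend continuously on $\xi$. They move points by at most $C\eta_0$, so $\varphi_\tau(K)\subset K'$ for small $\eta_0$.

Thus $\xi\mapsto(a_\tau\circ\varphi_\tau^{-1})_\tau$ is a continuous compact map of this set into itself. Schauder's theorem gives a fixed point $\xi_\tau=a_\tau\circ\varphi_\tau^{-1}$, which is Hölder continuous.

If $\xi_\tau$ is bounded in $C^{k,\alpha}$, then $v_\tau$, the maps $\varphi_\tau^{\pm1}$, and hence $\xi_\tau$ itself are bounded in $C^{k+1,\alpha}$ on $O$. So $\varphi:=\varphi_1$ is a smooth diffeomorphism supported in $\overline{O'}$.

**Step 3: Feasibility.** Put $m(\tau):=\int\xi_\tau$ and $j_\tau:=\det D\varphi_\tau$. Liouville's formula and a change of variables give
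$$\frac{j_\tau}{\rho_\tau}=\exp\Bigl(-\int_0^\tau m(\tau')\,\vartheta\circ\varphi_{\tau'}\,d\tau'\Bigr),\qquad m(\tau)=\int(\rho-1)\Bigl(\frac{j_\tau}{\rho_\tau}-1\Bigr).$$
The second identity uses $\int(\rho-1)=0$. Since $m$ is bounded, we obtain $|m(\tau)|\le C\int_0^\tau|m|$. Hence $m=0$ and $j_\tau=\rho_\tau$.

**Step 4: Proximity.** Put $Y:=\int_0^1|Dv_\tau|\circ\varphi_\tau\,d\tau$. Gronwall's inequality gives $|D\varphi-I|\le e^Y-1$. Since $1/2\le j_\tau\le2$, estimate (7) yields $\|Y\|_{L^s}\le Cs\,\|\rho-1\|_{L^s}$. Therefore
$$\|D\varphi-I\|_{L^q}\le\sum_{k\ge1}\frac{\|Y\|_{L^{kq}}^k}{k!}\le\|\rho-1\|_{L^q}\sum_{k\ge1}\frac{(Ckq)^k}{k!}\,\eta_0^{k-1}.$$
The series converges if $Ceq\,\eta_0<1$. Poincaré's inequality completes the proof. ∎

## A Extension with Prescribed Jacobian

The existence of volume-preserving PL maps is known [13, 4]. We include a proof, by mass transfer between neighboring triangles, because we need uniform bounds.

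*Proof of Lemma 3.2.* By the PL Schoenflies theorem, each $b\in\mathcal F$ extends to an embedding $u_0$ that is affine on the triangles of some subdivision of $D$. Moving the boundary vertices slightly gives extensions of all nearby members of $\mathcal F$. By compactness, finitely many subdivisions suffice, and the maps $u_0$ are uniformly bi-Lipschitz. It remains to carry the density $\rho$ to $J_{u_0}$ by a uniformly Lipschitz PL homeomorphism of $D$ that fixes $\partial D$.

Consider adjacent triangles $ABC$ and $ABE$ with constant densities. Identify them affinely with the halves of a square with diagonal $AB$ and center $X$, and let $\rho_1,\rho_2$ be the resulting densities.

Move $X$ to $X':=X+\tau(C-X)$, where $0<\tau\le1/2$, and extend affinely over the four triangles at $X$. The new density on $ABE$ is the constant $\rho_2/(1+\tau)$. On $ABC$, it is constant on each of the three triangles with apex $X'$.

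Now move $X'$ inside $ABC$ to $X+\tau'(C-X)$, where
$$\tau':=\frac{\mu}{\mu+\rho_1},\qquad\mu:=\frac{\tau\rho_2}{1+\tau}.$$
This makes the density on $ABC$ constant again. Both moves fix the boundary of the square. They are uniformly bi-Lipschitz as long as the densities stay in a compact subset of $(0,\infty)$, because $\tau'/\tau$ and $(1-\tau')/(1-\tau)$ are then bounded above and below.

So any sufficiently small amount of mass can be moved between adjacent triangles. The difference of our two mass distributions is a sum of bounded transfers along a spanning tree of the dual graph. Perform these transfers in sufficiently many equal rounds, so that all intermediate densities stay in a fixed compact range. The number of moves depends only on $D$, $\mathcal F$, and $\Gamma$. ∎

## B An Inward Flow with Constant Jacobian

**Lemma B.1.** *For each bounded Lipschitz domain $\Omega$, there is a compactly supported smooth vector field that has constant divergence near $\overline\Omega$ and whose flow maps $\overline\Omega$ into $\Omega$ for small positive times.*

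*Proof.* Patch the inward vertical directions of the Lipschitz charts by a partition of unity. This gives a smooth field $X_0$ that points into $\Omega$ and is uniformly transversal to $\partial\Omega$. The flow of every smooth field uniformly close to $X_0$ maps $\overline\Omega$ into $\Omega$ for small positive times.

Put $d:=\operatorname{div}X_0$. Let $\chi$ be a cutoff function that equals $1$ near $\partial\Omega$ and whose support has small area. Put
$$c:=\frac{\int_\Omega(1-\chi)\,d}{\int_\Omega(1-\chi)},\qquad X_1:=\nabla N*\bigl(\chi\,(d-c)\bigr).$$
The field $X_1$ is smooth and uniformly small. The function $(1-\chi)(d-c)$ on $\Omega$ has compact support and mean zero, so it is the divergence of some $X_2\in C_c^\infty(\Omega;\mathbb R^2)$. Then $X_0-X_1-X_2$ has divergence $c$ near $\overline\Omega$, and near $\partial\Omega$ it is uniformly close to $X_0$. Cut it off far from $\Omega$. ∎

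## References

1. E. Acerbi, N. Fusco. An approximation lemma for $W^{1,p}$ functions. In *Material Instabilities in Continuum Mechanics*, Oxford University Press, 1988.
2. A. Avila. On the regularization of conservative maps. *Acta Math.* 205 (2010).
3. J. M. Ball. Singularities and computation of minimizers for variational problems. In *Foundations of Computational Mathematics*, LMS Lecture Note Series 284, 2001.
4. M. Bertelson, J. Distexhe. PL approximations of symplectic manifolds. arXiv:2112.10118.
5. D. Burago, B. Kleiner. Separated nets in Euclidean space and Jacobians of biLipschitz maps. *Geom. Funct. Anal.* 8 (1998).
6. A. Clop, H. Jylhä. Sobolev regular flows of non-Lipschitz vector fields. *J. Differential Equations* 266 (2019).
7. S. Daneri, A. Pratelli. Smooth approximation of bi-Lipschitz orientation-preserving homeomorphisms. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 31 (2014).
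8. M. Foss, W. J. Hrusa, V. J. Mizel. The Lavrentiev gap phenomenon in nonlinear elasticity. *Arch. Ration. Mech. Anal.* 167 (2003).
9. G. P. Galdi. *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*. 2nd ed., Springer, 2011.
10. S. Hencl, P. Koskela. Regularity of the inverse of a planar Sobolev homeomorphism. *Arch. Ration. Mech. Anal.* 180 (2006).
11. S. Hencl, P. Koskela. *Lectures on Mappings of Finite Distortion*. Lecture Notes in Mathematics 2096, Springer, 2014.
12. S. Hencl, A. Pratelli. Diffeomorphic approximation of $W^{1,1}$ planar Sobolev homeomorphisms. *J. Eur. Math. Soc.* 20 (2018).
13. A. Henriques, I. Pak. Volume-preserving PL-maps between polyhedra. Preprint, 2004.
14. T. Iwaniec, L. V. Kovalev, J. Onninen. Diffeomorphic approximation of Sobolev homeomorphisms. *Arch. Ration. Mech. Anal.* 201 (2011).
15. T. Iwaniec, V. Šverák. On mappings with integrable dilatation. *Proc. Amer. Math. Soc.* 118 (1993).
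16. H. Knothe. Contributions to the theory of convex bodies. *Michigan Math. J.* 4 (1957).
17. C. T. McMullen. Lipschitz maps and nets in Euclidean space. *Geom. Funct. Anal.* 8 (1998).
18. C. Mora-Corral, A. Pratelli. Approximation of piecewise affine homeomorphisms by diffeomorphisms. *J. Geom. Anal.* 24 (2014).
19. J. Moser. On the volume elements on a manifold. *Trans. Amer. Math. Soc.* 120 (1965).
20. Y.-G. Oh. $C^0$-coerciveness of Moser's problem and smoothing area preserving homeomorphisms. Preprint, 2006.
21. A. Pratelli. On the bi-Sobolev planar homeomorphisms and their approximation. *Nonlinear Anal.* 154 (2017).
22. S. Scholtes, H. Schumacher, M. Wardetzky. Variational convergence of discrete elasticae. arXiv:1901.02228.
23. V. I. Yudovich. Non-stationary flows of an ideal incompressible fluid. *Zh. Vychisl. Mat. Mat. Fiz.* 3 (1963).
24. E. Zehnder. Note on smoothing symplectic and volume-preserving diffeomorphisms. In *Geometry and Topology*, Lecture Notes in Mathematics 597, Springer, 1977.
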